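\documentclass[reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defs}[theorem]{Definition}
\newtheorem*{assumptions}{Assumptions}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aa}{\mathfrak{A}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Xx}{\mathcal{X}}
\newcommand{\Zz}{\mathcal{Z}}
\newcommand{\Gg}{\mathcal{G}}
\newcommand{\Ww}{\mathcal{W}}
\newcommand{\Nn}{\mathcal{N}}
\newcommand{\Mm}{\mathcal{M}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Uu}{\mathcal{U}}
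\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\hn}{|\!|\!|}

\begin{document}

\title[Diffusion for Coupled Quantum Kicked Rotors]{Momentum Diffusion for Coupled Quantum Kicked Rotors in Two and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We place a quantum rotor at each site of $\ZZ^d$, $d\ge2$, and kick the system periodically with the potential $k\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y)+\lambda\sum_x\cos\theta_x$. We prove that strong coupling rules out dynamical localization. For almost every value of the effective Planck constant and every $\ve>0$, if $k$ is large, then the mean square displacement of the momentum of a rotor after $t$ kicks, averaged over the initial momenta, lies between $(1-\ve)Dt$ and $(1+\ve)Dt$ for all $t\geq1$. Here $D=dk^2+\lambda^2/2$ is the classical quasilinear rate. The momentum distribution at large times is Gaussian up to an error $\ve$, and the dynamics in the infinite temperature state is mixing, with countable Lebesgue spectrum. There is no external noise, and all parameters are kept fixed as $t\to\infty$.
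\end{abstract}

\maketitle

\section{Introduction}

A lattice of quantum rotors has at each site $x\in\ZZ^d$ an angle $\theta_x\in\TT=\RR/2\pi\ZZ$ and an integer valued momentum $p_x=-i\partial/\partial\theta_x$. One period of the kicked dynamics is described by the Floquet operator
\begin{equation}\label{eq-floquet}
\Uu_\omega=\exp\Big(-i\sum_x\big(\tfrac{\hbar}{2}\,p_x^2+\omega_xp_x\big)\Big)\,\exp\big(-iV(\theta)\big),
\end{equation}
where
\begin{equation}\label{eq-V}
V(\theta)=k\sum_{\langle x,y\rangle}\cos(\theta_x-\theta_y)+\lambda\sum_x\cos\theta_x .
\end{equation}
The first sum in \eqref{eq-V} runs over the bonds of $\ZZ^d$. The number $\hbar>0$ is the effective Planck constant, $k$ is the coupling, $\lambda$ is the strength of the individual kicks, and the $\omega_x\in\TT$ are Bloch phases. The infinite sums cause no difficulty. In one period the support of an observable grows by at most one lattice spacing, so at any given time we may restrict the sums to a large box without changing the result.

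We start all rotors with zero momentum and let $P_t^\omega(m)$ be the probability that $p_0=m$ after $t$ kicks. We write
\begin{equation}
P_t(m)=\E\,P_t^\omega(m),\qquad m\in\ZZ,
\end{equation}
for the average over independent, uniformly distributed $\omega_x$. This average also describes the translation invariant system with $\omega=0$. If that system is started in the momentum eigenstate $p=n$, then $p_0-n_0$ has the law $P_t^{\hbar n}$ at time $t$. For irrational $\hbar/2\pi$, Weyl's equidistribution theorem therefore identifies $P_t$ as the law of the momentum increment at infinite temperature, that is, for independent $n_x$ uniform in $\{-N,\dots,N\}$ with $N\to\infty$.

For $k=0$ we have independent copies of the quantum kicked rotor of Casati, Chirikov, Izrailev and Ford \cite{CCIF}. Its classical counterpart is the standard map, for which numerical and heuristic studies show that strong kicks make the momentum diffuse at about the quasilinear rate $\lambda^2/2$ \cite{Ch}. The quantum rotor is found to follow this diffusion for a finite time only, after which its energy saturates. This is called dynamical localization, and Fishman, Grempel and Prange \cite{FGP} explained it as Anderson localization in momentum space. Bourgain \cite{Bo} proved it for small kicks and typical parameters. Recently Shi and Wen \cite{SW} proved localization at all couplings for the nearest neighbor version of the model in \cite{FGP}. An arithmetic condition on $\hbar$ is needed in such results \cite{CG}.

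Whether dynamical localization survives in an infinite interacting system has been much debated. It does for certain rotors with linear kinetic energy \cite{KGRG}, and experiments on kicked gases have reported both its breakdown \cite{Cao} and its persistence \cite{Guo}. Notarnicola, Iemini, Rossini, Fazio, Silva and Russomanno \cite{N1} studied rotors with the cosine interaction \eqref{eq-V}, on a chain and on a complete graph. From the scaling theory of localization they predicted that the energy per site of infinitely many rotors is unbounded. Their mean field simulations gave growth like $t^a$ with $a<1$, the exponent approaching $1$ for strong kicks; see also \cite{N2}. We are not aware of a proof of delocalization for an infinite system of coupled quantum rotors at typical $\hbar$.

Rigorous results on related models are of two kinds. Diffusion for all times is known for a particle driven by Markovian noise, e.g., \cite{Sch}. For deterministic Floquet systems, decay of correlations or thermalization has been proved in the presence of an exact algebraic structure: for dual-unitary circuits \cite{BKP}, Clifford cellular automata \cite{KR,FK}, and Gaussian cellular automata \cite{GG}. The operator \eqref{eq-floquet} belongs to none of these classes.

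In this article we prove that in dimension $d\ge2$ strong coupling makes the energy grow linearly for all times. The proof begins with a percolation problem on the edge of the light cone. The relation between operator growth at maximal speed and directed percolation was observed by Nahum, Vijay and Haah \cite{NVH} for circuits that are random in space and time. Farshi, Richter, Toniolo, Pal and Masanes \cite{FRTPM} used it to prove operator growth at maximal speed, with positive probability, for random Floquet Clifford circuits in two dimensions. For the rotors we show that the Fourier modes on the edge of the light cone perform an exact Markov chain, and we control this chain by the usual contour argument \cite{Du}.

Growth of operators does not by itself give diffusion, since the part of an operator that falls behind the light cone could accumulate over long times. In addition, the rotors have a small divisor problem. The observable $e^{im\theta_x}$ feels the coupling only through
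\begin{equation}\label{eq-b}
b(m)=2k\,|\sin(\hbar m/2)| ,
\end{equation}
and $b(m)$ comes arbitrarily close to zero however large $k$ is. (The number $b(1)$ is the effective chaos parameter of Shepelyansky \cite{Sh}.) Thus there is no uniform lower bound on the probability of keeping up with the light cone. We deal with both difficulties by using the two directions of time together. Whatever falls behind is split into a piece that expands toward the past and a piece that expands toward the future. Both pieces carry newly created Fourier modes, which are rarely resonant. Iteration then writes an observable as a summable series of backward and forward martingale differences. Such representations go back to Gordin \cite{Go} and, for two directions of time, to Lyons and Zheng \cite{LZ}.

\begin{assumptions}
The following conditions are in force throughout.
\begin{enumerate}
\item[(I)] $d\ge2$, $k\ge1$, and $\lambda\in\RR$ is arbitrary.
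\item[(II)] $\hbar/2\pi$ is irrational, and
\begin{equation}\label{eq-eta}
\eta=\eta(k,\hbar):=\sum_{m=1}^\infty\frac{m^{-2/3}\,e^{-m/k}}{b(m)^4}<\infty .
\end{equation}
\end{enumerate}
\end{assumptions}

The number $\eta$ is our only small parameter. We denote by $C$ positive absolute constants, which may change from line to line. In particular, they do not depend on $d,k,\lambda$ or $\hbar$. We set
\begin{equation}
D=dk^2+\tfrac12\lambda^2 .
\end{equation}

\begin{theorem}\label{main}
For every $\ve\in(0,1)$ there is $\eta_\ve>0$, depending on $\ve$ only, such that $\eta<\eta_\ve$ implies the following.
\begin{enumerate}
\item[(i)] For all $t\ge1$,
\begin{equation}
(1-\ve)\,Dt\;\le\;\sum_{m\in\ZZ}m^2P_t(m)\;\le\;(1+\ve)\,Dt .
\end{equation}
\item[(ii)] The momentum is approximately Gaussian:
\begin{equation}
\limsup_{t\to\infty}\,\sup_{r\in\RR}\,\Big|\sum_{m\le r\sqrt{Dt}}P_t(m)-\int_{-\infty}^r\frac{e^{-s^2/2}}{\sqrt{2\pi}}\,ds\Big|\;\le\;\ve .
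\end{equation}
\item[(iii)] For all $T\ge1$ and $m\in\ZZ$,
\begin{equation}
\sum_{t=0}^{T-1}P_t(m)\;\le\;C\big(1+k^{-1}\sqrt T\,\big).
\end{equation}
\end{enumerate}
\end{theorem}

The hypothesis holds at strong coupling for typical $\hbar$. It also holds in the semiclassical regime, where the classical coupling $K=k\hbar$ is fixed.

\begin{cor}\label{cor-arith}
Let $\ve\in(0,1)$.
\begin{enumerate}
\item[(i)] Suppose that $\operatorname{dist}(m\hbar/2\pi,\ZZ)\ge\gamma m^{-\nu}$ for all $m\ge1$, where $\gamma>0$ and $1\le\nu<7/6$. (Almost every $\hbar$ satisfies such a condition.) Then the conclusions of Theorem~\ref{main} hold for all $k\ge k_0(\ve,\gamma,\nu)$.
\item[(ii)] Let $K\ge K_0(\ve)$ and $k=K/\hbar$. The proportion of $\hbar\in[h,2h]$ for which the conclusions of Theorem~\ref{main} hold tends to $1$ as $h\downarrow0$.
\end{enumerate}
\end{cor}

The diffusive exponent does not depend on averaging over $\omega$.

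\begin{cor}\label{cor-as}
Let $\eta<\eta_{1/2}$ and $\overline P{}^\omega_T=\frac1T\sum_{t=0}^{T-1}P_t^\omega$. For almost every $\omega$ and all $\sigma\in(0,\frac12)$,
\begin{equation}
\lim_{T\to\infty}\sum_{|m|\le T^{1/2-\sigma}}\overline P{}^\omega_T(m)=0
\qquad\text{and}\qquad
\lim_{T\to\infty}\frac{\log\sum_m m^2\,\overline P{}^\omega_T(m)}{\log T}=1 .
\end{equation}
\end{cor}

These results come from a study of the Heisenberg dynamics. Let $\Aa$ be the $C^*$-algebra generated by the unitary operators
\begin{equation}\label{eq-u}
u_x(0)=e^{i\theta_x},\qquad u_x(-1)=e^{i(\theta_x-\hbar p_x-\omega_x)},\qquad x\in\ZZ^d,
\end{equation}
acting on the functions of $(\omega,\theta)$ that are square integrable for the uniform product measure. The infinite temperature state $\tau$ is the expectation in the constant function $1$. The evolution $\alpha(A)=\Uu_\omega^*A\,\Uu_\omega$ preserves $\tau$, so it defines a unitary operator $U$ on the Hilbert space $\Hh=L^2(\Aa,\tau)$.

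\begin{theorem}\label{spec}
There is an absolute constant $\eta_*>0$ such that for $\eta<\eta_*$ the restriction of $U$ to $\Hh\ominus\CC1$ has Lebesgue spectrum of countably infinite multiplicity. In particular,
\begin{equation}\label{eq-mixing}
\lim_{|t|\to\infty}\tau\big(A'\,\alpha^t(A)\big)=\tau(A')\,\tau(A)\qquad\text{for all }A,A'\in\Aa,
\end{equation}
and the constants are the only conserved quantities in $\Hh$.
\end{theorem}

Let us say what is not proved. We do not show that $t^{-1}\sum_m m^2P_t(m)$ converges, nor that the error in Theorem~\ref{main}(ii) vanishes at fixed $k$. We also obtain no result for $d=1$, for weak coupling, or for one prescribed $\omega$.

Section~\ref{sec-form} sets up the algebra and the subspaces attached to half-spaces of the lattice. In Section~\ref{sec-step} we compute one time step on the edge of the light cone and derive the splitting described above. Section~\ref{sec-perc} contains the percolation estimate. In Section~\ref{sec-dec} we combine the two to obtain the martingale decomposition, from which the theorems and corollaries are deduced in Section~\ref{sec-proofs}.

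\section{The algebraic formalism}\label{sec-form}

\subsection{Monomials and the equation of motion}

Let $\Nn$ be the group of finitely supported functions $n:\ZZ^d\to\ZZ$, and let $\one_x\in\Nn$ be the indicator function of $x$. The generators \eqref{eq-u} at different sites commute, and $u_x(0)u_x(-1)=e^{i\hbar}u_x(-1)u_x(0)$. We use the notation $u(t)^n=\prod_xu_x(t)^{n_x}$. Integrating first over $\omega$ and then over $\theta$, we see that $\tau(u(-1)^{n'}u(0)^n)=0$ unless $n=n'=0$. Hence $\tau$ is a trace, and these monomials form an orthonormal basis of $\Hh$ for the inner product $\langle A,A'\rangle=\tau(A^*A')$. The symbol $\|\cdot\|$ always denotes the norm of $\Hh$. We regard elements of $\Aa$ as vectors in $\Hh$, and we let $\Aa$ act on $\Hh$ by left multiplication.

Conjugation by the first factor in \eqref{eq-floquet} replaces $\theta$ by $\theta+\hbar p+\omega$, so it permutes the monomials up to phases. Conjugation by the second factor acts on each local observable as an inner automorphism of $\Aa$. Thus $\alpha$ is an automorphism of $\Aa$ that preserves $\tau$. Since $\alpha(u_x(-1))=u_x(0)$, we can define $u_x(t)=\alpha^t(u_x(0))$ for all $t\in\ZZ$. For every $t$, the monomials $u(t-1)^{n'}u(t)^n$ form an orthonormal basis of $\Hh$. For a continuous function $f$ of finitely many angles we write $f(\theta(t))=\alpha^t(f(\theta))$.

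We have $u(1)^n=e^{iV}e^{in\cdot(\theta+\hbar p+\omega)}e^{-iV}$, and the Weyl relations give
\[
e^{in\cdot(\theta+\hbar p+\omega)}=u(-1)^{-n}e^{2in\cdot\theta-i\hbar\, n\cdot n},
\qquad
e^{iV(\theta)}u(-1)^{-n}=u(-1)^{-n}e^{iV(\theta-\hbar n)} .
\]
This yields the equation of motion
\begin{equation}\label{eq-motion}
u(t+1)^n=u(t-1)^{-n}\,\Phi_n(\theta(t)),
\end{equation}
where
\begin{equation}\label{eq-Phi}
\Phi_n(\theta)=\exp i\big(2n\cdot\theta-\hbar\,n\cdot n+V(\theta-\hbar n)-V(\theta)\big).
\end{equation}
The function $\Phi_n$ depends only on the angles within distance one of the support of $n$.

Let $\mathsf C$ be complex conjugation combined with $\omega\mapsto-\omega$, and set $\Theta(A)=e^{iV}\mathsf CA\,\mathsf Ce^{-iV}$. Conjugation by $e^{iV}\mathsf C$ takes $\Uu_\omega$ to its inverse. It follows that $\Theta$ is an antilinear automorphism of $\Aa$ with
\begin{equation}\label{eq-reversal}
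\Theta(u_x(t))=u_x(-t)^{-1},\qquad \tau(\Theta(A))=\overline{\tau(A)} .
\end{equation}
It extends to an antiunitary operator on $\Hh$ with $\Theta U=U^{-1}\Theta$, which we call time reversal.

\subsection{Half-spaces and their edges}

Let $\ell(x)=x_1+x_2$. We slice the lattice into the layers $\Gamma_j=\{x:\ell(x)=j\}$, and we let $\Nn_j$ be the set of $n\in\Nn$ supported in $\Gamma_j$. A site $y\in\Gamma_{j+1}$ has exactly two neighbors in $\Gamma_j$, namely $y-e_1$ and $y-e_2$. We call them the parents of $y$.

Let $\Ss_j^\pm(t)$ be the closure in $\Hh$ of the $C^*$-algebra generated by the $u_x(t)$ and $u_x(t\pm1)$ with $\ell(x)\le j$. Let $\Ll_j(t)$ be the closure of the $C^*$-algebra generated by the $u_x(t)$ with $\ell(x)\le j$ and the $u_x(t\pm1)$ with $\ell(x)\le j-1$. By \eqref{eq-motion}, the space $\Ll_j(t)$ does not depend on the choice of the sign. Using the bases of monomials we obtain the orthogonal decompositions
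\begin{align}
\Ll_j(t)&=\Ss_{j-1}^\pm(t)\oplus\Zz_j^\pm(t),&
\Zz_j^\pm(t)&:=\bigoplus_{0\ne n\in\Nn_j}u(t)^n\,\Ss_{j-1}^\pm(t),\label{eq-Z}\\
\Ss_j^\pm(t)&=\Ll_j(t)\oplus\Xx_j^\pm(t),&
\Xx_j^\pm(t)&:=\bigoplus_{0\ne n\in\Nn_j}u(t\pm1)^n\,\Ll_j(t).\label{eq-X}
\end{align}
For $f$ in $\Zz_j^\pm(t)$ or $\Xx_j^\pm(t)$, we denote by $f_n$ its component in the $n$-th summand, and we call $n$ a mode of $f$ if $f_n\neq0$. Time reversal maps $\Zz_j^\pm(t)$ onto $\Zz_j^\mp(-t)$ and $\Xx_j^\pm(t)$ onto $\Xx_j^\mp(-t)$, and it changes the sign of the modes.

Directly from the definitions,
\begin{equation}\label{eq-incl}
\Ss_{j-1}^-(t)=\Ss_{j-1}^+(t-1)\subset\Ll_j(t-1)\subset\Ss_j^-(t-1).
\end{equation}
In particular $\Zz_j^-(t)\subset\Xx_j^+(t-1)$, and this inclusion respects the summands. Moreover, for $a\in\ZZ$ the spaces $\Ss^-_{a-t}(t)$ increase as $t$ decreases. We set
\begin{equation}\label{eq-G}
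\Gg_a=\overline{\bigcup_{t\in\ZZ}\Ss_{a-t}^-(t)},\qquad \Ww_a=\Gg_a\ominus\Gg_{a-1}.
\end{equation}
Here $\Gg_{a-1}\subset\Gg_a$ and $U\Gg_a=\Gg_{a+1}$. So the spaces $\Ww_a$ of martingale differences are mutually orthogonal, and $U\Ww_a=\Ww_{a+1}$.

\subsection{The Kato norm}

As in Kato's theory of smooth operators \cite{Ka}, we measure decay in time by
\begin{equation}\label{eq-kato}
\hn f\hn=\sup_{\|g\|\le1}\Big(\sum_{t\in\ZZ}|\langle g,U^tf\rangle|^2\Big)^{1/2}\in[0,\infty],\qquad f\in\Hh .
\end{equation}
This functional dominates $\|f\|$ and is invariant under $\Theta$. It is subadditive and lower semicontinuous on $\Hh$, hence countably subadditive on convergent series. By Bessel's inequality, $\hn w\hn=\|w\|$ for $w\in\Ww_a$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq-sum}
\Big\|\sum_{t=0}^{T-1}U^tf\Big\|\le\sqrt T\;\hn f\hn .
\end{equation}

\section{One step on the edge of the light cone}\label{sec-step}

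For $R\ge0$ the squares $J_m(R)^2$, $m\in\ZZ$, of the Bessel functions form a probability distribution. We have $|J_0(R)|<1$ for $R>0$, and the behavior of $J_0$ at zero and at infinity gives
\begin{equation}\label{eq-J0}
J_0(R)^2\le\frac CR,\qquad\frac1{1-J_0(R)^2}\le C\,(1+R^{-2}),\qquad R>0 .
\end{equation}
The next lemma explains the form of $\eta$.

\begin{lemma}\label{lem-bessel}
There is an absolute constant $C_0$ such that
\begin{equation}\label{eq-bessel}
\sum_{m\ne0}J_m(R)^2\,b(m)^{-4}\le C_0\,\eta\sum_{m\neq0}J_m(R)^2\qquad\text{for }0\le R\le4k .
\end{equation}
\end{lemma}

\begin{proof}
Since $J_{-m}^2=J_m^2$, it suffices to show that
\[
J_m(R)^2\le C\,m^{-2/3}e^{-m/k}\,\big(1-J_0(R)^2\big)\qquad\text{for } m\ge1 .
\]
We use the elementary bound $|J_m(R)|\le(R/2)^m/m!$ and the bound $|J_m(R)|\le m^{-1/3}$, valid for all $R\ge0$ \cite{La}. If $R\le1$, the first one gives $J_m(R)^2\le R^2/(m!)^2$, which is enough by \eqref{eq-J0} and $k\ge1$. If $1\le R\le4k$, then $1-J_0(R)^2\ge1/C$. In this case we use the second bound for $m\le20k$, while for $m>20k$ the first gives $J_m(R)^2\le(2ek/m)^{2m}\le e^{-2m}$.
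\end{proof}

The leading site of $0\neq n\in\Nn_j$ is the largest site $x^*$ of its support in the lexicographic order, with the first coordinates compared first. We set
\begin{equation}
b_*(n)=b(n_{x^*}),\qquad\rho(n)=J_0(b_*(n))^2<1 .
\end{equation}
Both functions are even in $n$. For $n\in\Nn_j$, $n'\in\Nn_{j+1}$ and $\theta\in\TT^{\Gamma_j}$ we define
\begin{equation}\label{eq-q}
q(n,n';\theta)=\prod_{y\in\Gamma_{j+1}}J_{n'_y}(R_y)^2,\qquad
R_y=k\,\Big|\sum_{x\in\{y-e_1,\,y-e_2\}}(e^{-i\hbar n_x}-1)\,e^{i\theta_x}\Big| .
\end{equation}
We have $R_y\le4k$, and $R_y=0$ for all but finitely many $y$. So $q(n,\cdot\,;\theta)$ is a product probability measure on $\Nn_{j+1}$.

Let $n\ne0$ and $y=x^*+e_1$. The other parent $x^*+e_1-e_2$ of $y$ is not in the support of $n$, so $R_y=b_*(n)$. Therefore
\begin{equation}\label{eq-rho}
q(n,0;\theta)\le\rho(n)\qquad\text{for all }\theta .
\end{equation}
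Next, the event that $y$ is the leading site of $n'$ is the intersection of $\{n'_y\ne0\}$ with an event that depends only on the other coordinates. Applying Lemma~\ref{lem-bessel} to $n'_y$ and summing over $y$, we get
\begin{equation}\label{eq-fresh}
\sum_{n'\ne0}q(n,n';\theta)\,b_*(n')^{-4}\le C_0\,\eta\sum_{n'\ne0}q(n,n';\theta)\qquad\text{for all }n\text{ and }\theta .
\end{equation}

\begin{defs}
A vector $z\in\Zz_j^\pm(t)$ is regular if
\begin{equation}\label{eq-regular}
\sum_{n\ne0}b_*(n)^{-4}\,\|z_n\|^2\le C_0\,\eta\,\|z\|^2 .
\end{equation}
\end{defs}

Regularity is preserved by time reversal. By Fatou's Lemma, the regular vectors form a closed subset of $\Zz_j^\pm(t)$.

Let $f\in\Xx_j^+(t)$, and write $f_n=u(t+1)^ng_n$ with $g_n\in\Ll_j(t)$. We denote by $\mu_n$ the joint spectral measure of the commuting unitary operators $u_x(t)$, $x\in\Gamma_j$, in the vector $g_n$. It is a measure on $\TT^{\Gamma_j}$ of total mass $\|f_n\|^2$. Let $B:\Xx_j^+(t)\to\Xx_j^-(t)$ be the restriction of the orthogonal projection onto $\Xx_j^-(t)$.

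\begin{lemma}\label{lem-step}
With this notation the following holds.
\begin{enumerate}
\item[(i)] $Bf_n$ lies in the summand of $\Xx_j^-(t)$ with index $-n$, and
\begin{equation}
\|Bf_n\|^2=\int q(n,0;\theta)\,d\mu_n(\theta)\le\rho(n)\,\|f_n\|^2 .
\end{equation}
\item[(ii)] $z=f-Bf$ is a regular vector in $\Zz_{j+1}^-(t)$, and
\begin{equation}\label{eq-weights}
\|z_{n'}\|^2=\sum_{n\ne0}\int q(n,n';\theta)\,d\mu_n(\theta)\qquad\text{for }0\ne n'\in\Nn_{j+1} .
\end{equation}
\item[(iii)] If $f\in\Zz_j^-(t+1)$, then $\mu_n$ is $\|f_n\|^2$ times the uniform probability measure.
\end{enumerate}
\end{lemma}

\begin{proof}
For $n\in\Nn_j$ the function $\Phi_n$ depends on the layers $j-1$, $j$ and $j+1$. Given $y\in\Gamma_{j+1}$, the terms in the exponent of \eqref{eq-Phi} that contain $\theta_y$ add up to
\[
k\sum_{x\in\{y-e_1,\,y-e_2\}}\big(\cos(\theta_x-\hbar n_x-\theta_y)-\cos(\theta_x-\theta_y)\big)=R_y\cos(\theta_y-\psi_y),
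\]
where $\psi_y$ depends only on the angles of the parents of $y$. We expand $\Phi_n$ in the angles of $\Gamma_{j+1}$, using $e^{iR\cos\psi}=\sum_mi^mJ_m(R)e^{im\psi}$. This gives a uniformly convergent series
\[
\Phi_n(\theta)=\sum_{n'\in\Nn_{j+1}}e^{in'\cdot\theta}\,\Phi_{n,n'}(\theta),\qquad|\Phi_{n,n'}(\theta)|^2=q(n,n';\theta),
\]
with continuous coefficients $\Phi_{n,n'}$ that depend only on the layers $j-1$ and $j$. The operators $u(t)^{n'}$ and $u(t-1)^{-n}$ commute, because they involve different sites. Hence \eqref{eq-motion} gives
\begin{equation}\label{eq-expand}
f_n=\sum_{n'\in\Nn_{j+1}}u(t)^{n'}h_{n,n'},\qquad h_{n,n'}=u(t-1)^{-n}\,\Phi_{n,n'}(\theta(t))\,g_n .
\end{equation}
Since $\Phi_{n,n'}(\theta(t))g_n\in\Ll_j(t)$, the vector $h_{n,n'}$ lies in the summand with index $-n$ of $\Xx_j^-(t)\subset\Ss_j^-(t)$. Its squared norm is $\int q(n,n';\theta)\,d\mu_n$.

By \eqref{eq-Z} and \eqref{eq-X}, the vectors $u(t)^{n'}h_{n,n'}$ with different pairs $(n,n')$ are orthogonal. Those with $n'\ne0$ lie in $\Zz_{j+1}^-(t)$, which is orthogonal to $\Xx_j^-(t)$. So $Bf_n=h_{n,0}$. Together with \eqref{eq-rho} this proves (i) and \eqref{eq-weights}. The regularity of $z$ follows from \eqref{eq-weights} and \eqref{eq-fresh}.

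In case (iii) we have $g_n\in\Ss_{j-1}^-(t+1)=\Ss_{j-1}^+(t)$. By \eqref{eq-Z}, $\langle g_n,u(t)^{\tilde n}g_n\rangle=0$ for $0\ne\tilde n\in\Nn_j$. Thus all nontrivial Fourier coefficients of $\mu_n$ vanish.
\end{proof}

A resonant mode of $f$ is left almost unchanged by $B$, so the spaces $\Xx_j^+(t)$ and $\Xx_j^-(t)$ meet at angle zero. We compensate for this with the weighted norm
\begin{equation}\label{eq-N}
N(f)=\Big(\sum_{n\ne0}\frac{\|f_n\|^2}{1-\rho(n)}\Big)^{1/2},\qquad f\in\Xx_j^\pm(t).
\end{equation}

\begin{prop}\label{prop-split}
Let $f\in\Xx_j^+(t)$ with $N(f)<\infty$. Then $f=z^-+z^+$ with regular vectors $z^\pm\in\Zz_{j+1}^\pm(t)$ such that
\begin{equation}\label{eq-split}
\|z^-\|\le N(f),\qquad\|z^+\|^2\le\sum_{n\ne0}\frac{\rho(n)}{1-\rho(n)}\,\|f_n\|^2\le N(f)^2 .
\end{equation}
The same holds for $f\in\Xx_j^-(t)$, with $z^+$ and $z^-$ exchanged in \eqref{eq-split}.
\end{prop}

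\begin{proof}
Suppose first that $f$ has finitely many modes. By Lemma~\ref{lem-step}(i), the operator $B^*B$ preserves each summand of $\Xx_j^+(t)$, and $0\le B^*B\le\rho(n)$ on the $n$-th one. So we can define
\[
f'=(1-B^*B)^{-1}f,\qquad z^-=f'-Bf',\qquad z^+=Bf'-B^*Bf' .
\]
Clearly $z^-+z^+=f$. By Lemma~\ref{lem-step}(ii), $z^-$ is a regular vector in $\Zz_{j+1}^-(t)$. The adjoint $B^*$ is the orthogonal projection onto $\Xx_j^+(t)$, restricted to $\Xx_j^-(t)$. Hence the time reverse of Lemma~\ref{lem-step}(ii), applied to $Bf'\in\Xx_j^-(t)$, shows that $z^+$ is a regular vector in $\Zz_{j+1}^+(t)$. By the Pythagorean theorem,
\begin{align*}
\|z^-\|^2&=\|f'\|^2-\|Bf'\|^2=\langle f,(1-B^*B)^{-1}f\rangle,\\
\|z^+\|^2&=\|Bf'\|^2-\|B^*Bf'\|^2=\langle f,B^*B\,(1-B^*B)^{-1}f\rangle,
\end{align*}
and \eqref{eq-split} follows. The maps $f\mapsto z^\pm$ are linear and bounded with respect to $N$, and regularity passes to limits. So the result extends to all $f$ with $N(f)<\infty$. The last statement follows by time reversal.
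\end{proof}

\section{A percolation estimate}\label{sec-perc}

In the situation of Lemma~\ref{lem-step}(iii), the squared norms of the components evolve by the stochastic matrix
\begin{equation}\label{eq-Q}
Q(n,n')=\int q(n,n';\theta)\,d\theta ,
\end{equation}
where $d\theta$ is the uniform probability measure. Fix $j$, and let $(\mathbf n_s)_{s\ge0}$, with $\mathbf n_s\in\Nn_{j+s}$, be a Markov chain with transition matrix $Q$. In one step we draw independent uniform angles on the current layer and then sample the next layer from \eqref{eq-q}. The state $0$ is absorbing, and we let $\zeta=\inf\{s:\mathbf n_s=0\}$. In this section and the next, $\PP$ and $\E$ refer to this chain.

From now on, ``$\eta$ small'' means that $\eta$ is less than a suitable absolute constant.

\begin{prop}\label{prop-perc}
Let $\eta$ be small. Suppose that $\mathbf n_0\ne0$ and $\E\,b_*(\mathbf n_0)^{-4}\le C_0\eta$. Then
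\begin{equation}\label{eq-ext}
\E\big(16^\zeta;\,\zeta<\infty\big)\le C\eta^{1/20},
\end{equation}
and for all $s\ge0$,
\begin{equation}\label{eq-ext2}
\E\Big(\frac1{1-\rho(\mathbf n_s)};\,\zeta=s+1\Big)\le C\,\eta^{1/40}\,4^{-s} .
\end{equation}
\end{prop}

\begin{proof}
Let $\Ff_s$ be the $\sigma$-algebra generated by $\mathbf n_0,\dots,\mathbf n_s$, and let $\Ff_{-1}$ be trivial. By \eqref{eq-fresh} and the hypothesis,
\begin{equation}\label{eq-lead}
\E\big(b_*(\mathbf n_s)^{-4};\,\mathbf n_s\ne0\;\big|\;\Ff_{s-1}\big)\le C_0\eta\qquad\text{for all }s\ge0 .
\end{equation}
Set $\Lambda=\eta^{-1/5}$. A site $y\in\Gamma_{j+s}$ is called strong if $b(\mathbf n_s(y))\ge\Lambda$. For $s\geq1$, we say that $y$ fails if it has a strong parent but is not strong itself.

\emph{Step 1: failures are rare.} Condition on $\Ff_s$, and let $y\in\Gamma_{j+s+1}$ have a strong parent. Then $R_y$ is the modulus of the sum of two complex numbers with independent uniform arguments, one of which has modulus at least $\Lambda$. So $R_y\ge\Lambda|\sin\psi|$ with $\psi$ uniform, and $R_y<\Lambda^{1/2}$ has probability at most $\Lambda^{-1/2}$. Given the angles, if $R_y\ge\Lambda^{1/2}$, then $\mathbf n_{s+1}(y)=0$ has probability at most $C\Lambda^{-1/2}$ by \eqref{eq-J0}. By Lemma~\ref{lem-bessel}, the probability that $\mathbf n_{s+1}(y)\ne0$ and $y$ is not strong is at most $C_0\Lambda^4\eta$. Altogether, $y$ fails with conditional probability at most
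\[
\delta:=C\eta^{1/10}.
\]
Two distinct sites of a layer whose first coordinates have the same parity have no common parent. The entries of $\mathbf n_{s+1}$ in one parity class are therefore conditionally independent. Keeping the larger class in each layer and conditioning successively, we get
\begin{equation}\label{eq-fail}
\PP\big(\text{all sites of }A\text{ fail}\;\big|\;\Ff_s\big)\le\delta^{|A|/2}
\end{equation}
for every finite set $A\subset\{x:\ell(x)>j+s\}$.

\emph{Step 2: finite clusters are short.} The cluster of a strong site $x\in\Gamma_{j+s}$ is the set of sites that can be reached from $x$ by steps $e_1$ and $e_2$ through strong sites, including $x$ itself. The cluster of a site that is not strong is empty. The height $H$ of a cluster is the number of layers it meets.

Suppose that $1\le H<\infty$. In the plane $x+\RR e_1+\RR e_2$, take the union of the closed unit squares centered at the sites of the cluster. Its outer boundary is a closed lattice polygon that contains the left side of the square of $x$. Let $L$ be its length. The cluster contains a site $x+ie_1+i'e_2$ with $i,i'\ge0$ and $i+i'=H-1$, so $L\ge2(H+1)$. Exactly $L/2$ unit edges of the polygon have outer normal $e_1$ or $e_2$. The site just outside such an edge has a parent in the cluster but does not belong to the cluster, so it fails. A site arises in this way from at most two edges. Hence the polygon determines at least $L/4$ failing sites.

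There are at most $3^L$ polygons of length $L$ through a given edge. By \eqref{eq-fail},
\begin{equation}\label{eq-contour}
\E\big(16^{H+1};\,1\le H<\infty\;\big|\;\Ff_s\big)\le\sum_{L\ge4}4^L\,3^L\,\delta^{L/8}\le C\delta^{1/2}.
\end{equation}

\emph{Step 3: restarting.} Let $\sigma_1=0$. If $\sigma_i$ has been defined and $\mathbf n_{\sigma_i}\ne0$, we start the $i$-th trial: we let $H_i$ be the height of the cluster of the leading site of $\mathbf n_{\sigma_i}$. If $H_i<\infty$, we set $\sigma_{i+1}=\sigma_i+H_i+1$. Note that $\sigma_{i+1}-1$ is a stopping time, being the first time from $\sigma_i$ on at which this cluster has no site in the current layer.

By \eqref{eq-lead}, the conditional probability given $\Ff_{\sigma_i-1}$ that the $i$-th trial starts and $H_i=0$ is at most $C_0\Lambda^4\eta=C_0\eta^{1/5}$. Combining this with \eqref{eq-contour}, we obtain
\[
\E\big(16^{H_i+1};\,\mathbf n_{\sigma_i}\ne0,\ H_i<\infty\;\big|\;\Ff_{\sigma_i-1}\big)\le\beta:=C\eta^{1/20} .
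\]
If $\zeta<\infty$, then all clusters are finite and there is a last trial, say the $r$-th, with $r\ge1$. In this case $\mathbf n_{\sigma_{r+1}}=0$, so $\zeta\le\sigma_{r+1}=\sum_{i\le r}(H_i+1)$. Therefore $\E(16^\zeta;\zeta<\infty)\le\sum_{r\ge1}\beta^r$, which is \eqref{eq-ext}.

Finally, \eqref{eq-J0} and \eqref{eq-lead} give $\E((1-\rho(\mathbf n_s))^{-2};\mathbf n_s\ne0)\le C$, while \eqref{eq-ext} gives $\PP(\zeta=s+1)\le C\eta^{1/20}16^{-s}$. So \eqref{eq-ext2} follows from the Cauchy--Schwarz inequality.
\end{proof}

\begin{remark}
This is where $d\ge2$ is needed. On a chain each layer is a single site, and the corresponding Markov chain is absorbed in one step with probability $J_0(b(m))^2$, where $b(m)\le2k$. There is no branching to make up for these losses.
\end{remark}

\section{A martingale decomposition}\label{sec-dec}

In this section $\eta$ is small, and we set
\begin{equation}
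\kappa=\eta^{1/80}.
\end{equation}
We first show that a regular vector is a martingale difference, up to regular vectors of much smaller norm.

\begin{lemma}\label{lem-escape}
Let $z\in\Zz_j^-(t)$ be regular. Then
\begin{equation}\label{eq-escape}
z=w+\sum_{s=0}^\infty\big(z^{s,-}+z^{s,+}\big),
\end{equation}
where $w\in\Ww_{j+t}$, $\|w\|\le\|z\|$, and the $z^{s,\pm}\in\Zz_{j+s+1}^\pm(t-s-1)$ are regular vectors with
\begin{equation}\label{eq-escape2}
\|z^{s,\pm}\|\le C\kappa\,2^{-s}\,\|z\| .
\end{equation}
\end{lemma}

\begin{proof}
We may take $\|z\|=1$. Start the Markov chain with $\PP(\mathbf n_0=n)=\|z_n\|^2$. Since $z$ is regular, Proposition~\ref{prop-perc} applies.

Let $z^0=z$. Given $z^s\in\Zz_{j+s}^-(t-s)\subset\Xx_{j+s}^+(t-s-1)$, we use Lemma~\ref{lem-step} to write
\[
z^s=f^s+z^{s+1},\qquad f^s=Bz^s\in\Xx_{j+s}^-(t-s-1),\qquad z^{s+1}\in\Zz_{j+s+1}^-(t-s-1).
\]
Part (iii) of that lemma applies at every step. By induction we get, for $n\ne0$,
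\begin{equation}\label{eq-law}
\|(z^s)_n\|^2=\PP(\mathbf n_s=n),\qquad\|(f^s)_{-n}\|^2=\PP(\mathbf n_s=n,\ \zeta=s+1).
\end{equation}

The spaces $\Mm_s=\Ss_{j+s-1}^-(t-s)$ increase with $s$, and their union is dense in $\Gg_{j+t-1}$. We have $f^s\in\Mm_{s+1}$ and $z^s\perp\Mm_s$. Since $z=f^0+\dots+f^{s-1}+z^s$, the sum $f^0+\dots+f^{s-1}$ is the orthogonal projection of $z$ onto $\Mm_s$. Hence $\sum_sf^s$ converges to the projection of $z$ onto $\Gg_{j+t-1}$. As $z\in\Ss_j^-(t)\subset\Gg_{j+t}$, the vector $w=z-\sum_sf^s$ belongs to $\Ww_{j+t}$, and $\|w\|\le1$.

By \eqref{eq-law}, $N(f^s)^2$ equals the left hand side of \eqref{eq-ext2}. So $N(f^s)\le C\kappa2^{-s}$, and Proposition~\ref{prop-split} gives $f^s=z^{s,-}+z^{s,+}$ with the required properties.
\end{proof}

\begin{theorem}\label{thm-dec}
Let $\eta$ be small.
\begin{enumerate}
\item[(i)] $\hn f\hn\le4N(f)$ for all $f\in\Xx_j^\pm(t)$.
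\item[(ii)] Let $f\in\Xx_j^+(t)$, and suppose that $b_*(n)\ge\frac12b(1)$ for every mode $n$ of $f$. Then there is $w\in\Ww_{j+t+1}$ such that
\begin{equation}\label{eq-approx}
\hn f-w\hn\le C\kappa\,\|f\| .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{proof}
By Lemma~\ref{lem-escape} and its time reverse, every regular vector $z$ is the sum of a vector of Kato norm at most $\|z\|$ and of countably many regular vectors whose norms add up to at most $C\kappa\|z\|\le\frac12\|z\|$. We apply this statement to the new regular vectors and iterate. After $r$ rounds, $z$ is the sum of a vector of Kato norm at most $2\|z\|$ and a remainder of norm at most $2^{-r}\|z\|$. By lower semicontinuity,
\begin{equation}\label{eq-reg-kato}
\hn z\hn\le2\|z\|\qquad\text{for every regular vector }z .
\end{equation}
Part (i) follows from \eqref{eq-reg-kato} and Proposition~\ref{prop-split}.

For (ii), note that $\eta\ge e^{-1}b(1)^{-4}$ by \eqref{eq-eta}. So \eqref{eq-J0} gives $\rho(n)\le C\eta^{1/4}\le\frac12$ for the modes of $f$. Proposition~\ref{prop-split} yields $f=z^-+z^+$ with $\|z^-\|\le2\|f\|$ and $\|z^+\|\le C\eta^{1/8}\|f\|$. Let $w\in\Ww_{j+t+1}$ be the vector that Lemma~\ref{lem-escape} associates with $z^-\in\Zz_{j+1}^-(t)$. By \eqref{eq-escape2} and \eqref{eq-reg-kato},
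\[
\hn f-w\hn\le\hn z^--w\hn+\hn z^+\hn\le C\kappa\|z^-\|+2\|z^+\|\le C\kappa\|f\| . \qedhere
\]
\end{proof}

\section{Proofs of the main results}\label{sec-proofs}

\begin{proof}[Proof of Theorem~\ref{spec}]
Let $f=u(-1)^{n'}u(0)^n$ be a nonconstant monomial, and let $\Gamma_j$ be the highest layer that meets the support of $n$ or of $n'$. If $n$ does not vanish on $\Gamma_j$, then $f\in\Xx_j^+(-1)$. Otherwise $f\in\Xx_j^-(0)$. In both cases $f$ has a single mode, so $\hn f\hn<\infty$ by Theorem~\ref{thm-dec}(i). The spectral measure of $f$ then has square summable Fourier coefficients, and hence is absolutely continuous. These monomials span $\Hh\ominus\CC1$, so $U$ has purely absolutely continuous spectrum on this space. The Riemann--Lebesgue Lemma gives \eqref{eq-mixing}.

The vectors $u_x(0)$, $x\in\Gamma_0$, span an infinite dimensional subspace of $\Xx_0^+(-1)$ to which Theorem~\ref{thm-dec}(ii) applies. For small $\eta$, the projection onto $\Ww_0$ is therefore injective on this subspace, and $\dim\Ww_0=\infty$. So $U$ acts on $\bigoplus_a\Ww_a\subset\Hh\ominus\CC1$ as a bilateral shift of infinite multiplicity. Since $\Hh$ is separable, the theorem follows.
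\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
(i) We have $\alpha(p_0)=p_0+F$, with the force
\[
F=-\frac{\partial V}{\partial\theta_0}=k\sum_{|y|=1}\sin(\theta_0-\theta_y)+\lambda\sin\theta_0 .
\]
Since $p_0$ annihilates the initial state,
\begin{equation}\label{eq-energy}
\sum_mm^2P_T(m)=\Big\|\sum_{t=0}^{T-1}U^tF\Big\|^2 .
\end{equation}
Write $F=F_0+F_1$, where $F_1$ consists of the two terms with $y=e_1$ and $y=e_2$. Then $\|F_0\|^2+\|F_1\|^2=\|F\|^2=D$. Moreover $\langle F_1,UF_0\rangle=0$, because $F_1$ is a combination of nonconstant monomials in $u(0)$, and $UF_0$ is a combination of monomials in $u(1)$.

For $j=0,1$ we have $F_j\in\Xx_j^+(-1)$, and all nonzero entries of the modes of $F_j$ equal $\pm1$. Theorem~\ref{thm-dec}(ii) gives $w_j\in\Ww_j$ with $\hn F_j-w_j\hn\le C\kappa\sqrt D$. By the orthogonality of the spaces $\Ww_a$,
\[
\Big\|\sum_{t=0}^{T-1}U^t(w_0+w_1)\Big\|^2=T\big(\|w_0\|^2+\|w_1\|^2\big)+2(T-1)\operatorname{Re}\langle w_1,Uw_0\rangle ,
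\]
and the right hand side differs from $DT$ by at most $C\kappa DT$. By \eqref{eq-sum}, the vector $\sum_{t<T}U^t(F-w_0-w_1)$ has norm at most $C\kappa\sqrt{DT}$. Hence
\begin{equation}\label{eq-var}
\Big|\sum_mm^2P_T(m)-DT\Big|\le C\kappa\,DT\qquad\text{for all }T\ge1 .
\end{equation}

(ii) Let $\phi_t(\xi)=\sum_mP_t(m)e^{i\xi m}$. Let $\Xi$ be the set of $\xi\in\RR$ such that $\xi\equiv\hbar l$ modulo $2\pi$ for some integer $l\ne0$. This set is dense in $\RR$. For $\xi\in\Xi$ we consider
\begin{equation}\label{eq-v}
v=e^{il(\hbar p_0+\omega_0)}=e^{il\omega_0}e^{i\xi p_0},
\end{equation}
which equals $u_0(0)^lu_0(-1)^{-l}$ up to a phase. Thus $v\in\Xx_0^+(-1)\subset\Gg_0$, its only mode is $l\one_0$, and
\begin{equation}\label{eq-phi}
\phi_t(\xi)=\langle v,U^tv\rangle .
\end{equation}

In the rest of the proof of (ii), the constants in $O(\cdot)$ may depend on $d,k,\lambda$, but not on $t$ or $\xi$. We have, in operator norm,
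\[
\alpha(v)=e^{i(V(\theta)-V(\theta+\xi\one_0))}\,v=\big(\vartheta+i\xi F+\xi^2G+O(|\xi|^3)\big)\,v,
\]
where $\vartheta=1-\frac12D\xi^2$ and $G=\frac12(D-F^2+i\,\partial F/\partial\theta_0)$. Note that $\tau(G)=0$. Inserting this in \eqref{eq-phi} and solving the resulting recursion, we get for small $\xi$
\begin{equation}\label{eq-duhamel}
\phi_T(\xi)=\vartheta^T+\sum_{t=0}^{T-1}\vartheta^{T-1-t}\Big(i\xi\,\langle v,U^t(Fv)\rangle+\xi^2\langle v,U^t(Gv)\rangle\Big)+O(T|\xi|^3).
\end{equation}
Fix $s\ne0$, and choose $\xi=\xi_T\in\Xi$ within $1/T$ of $s/\sqrt{DT}$. As $T\to\infty$, we have $\vartheta^T\to e^{-s^2/2}$ and $T|\xi|^3\to0$. Also $\phi_T(\xi)-\phi_T(s/\sqrt{DT})\to0$, because $|\phi_T'|\le\sqrt{2DT}$ by \eqref{eq-var}.

Consider the terms with $G$. They add up to $\xi^2\sum_{t<T}\tau(\alpha^t(G)A_t)$, where $A_t=\vartheta^{T-1-t}\alpha^t(v)v^*$. We have $\|A_t\|\le1$ and $\|A_{t+1}-A_t\|=O(|\xi|)$. Cut the sum into blocks of a fixed length $M$, and replace $A_t$ by its first value in each block. This bounds the sum by
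\[
\xi^2T\,\Big\|\frac1M\sum_{t=0}^{M-1}U^tG\Big\|+O(MT|\xi|^3)+O(M\xi^2).
\]
Let $T\to\infty$ and then $M\to\infty$. By Theorem~\ref{spec} and the mean ergodic theorem, the terms with $G$ do not contribute in the limit.

Now consider the terms with $F$. For large $T$ we have $F_jv\in\Xx_j^+(-1)$, $j=0,1$, and the nonzero entries of the modes of these vectors are $\pm1$ or $l\pm1$. Since $b(l\pm1)\to b(1)$ as $\xi\to0$, Theorem~\ref{thm-dec}(ii) gives $w'_j\in\Ww_j$ with $\hn F_jv-w'_j\hn\le C\kappa\sqrt D$. As $v\in\Gg_0$, we have $\langle v,U^tw_j'\rangle=0$ whenever $j+t\ge1$. Therefore
\[
\sum_{t=0}^{T-1}|\langle v,U^t(Fv)\rangle|\le\|w_0'\|+C\kappa\sqrt{DT}\le C\sqrt D+C\kappa\sqrt{DT} .
\]
We conclude from \eqref{eq-duhamel} that
\begin{equation}\label{eq-char}
\limsup_{T\to\infty}\big|\phi_T\big(s/\sqrt{DT}\big)-e^{-s^2/2}\big|\le C\kappa\,|s| .
\end{equation}

By Esseen's inequality \cite[Section~XVI.3]{Fe}, for every $S>0$ the supremum in (ii) at time $T$ is at most
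\[
\frac1\pi\int_{-S}^S\big|\phi_T\big(s/\sqrt{DT}\big)-e^{-s^2/2}\big|\,\frac{ds}{|s|}+\frac CS .
\]
The integrand is bounded uniformly in $T$, by the bound on $\phi_T'$. So \eqref{eq-char} and Fatou's Lemma bound the upper limit by $C\kappa S+C/S$. We take $S=\kappa^{-1/2}$ and obtain the bound $C\sqrt\kappa$. Parts (i) and (ii) thus hold if $\eta_\ve$ is small enough.

(iii) Let $\xi\in\Xi$ with $|\xi|\le\pi$. By \eqref{eq-phi},
\[
\chi_T(\xi):=1+\sum_{t=1}^{T-1}\Big(1-\frac tT\Big)\big(\phi_t(\xi)+\phi_t(-\xi)\big)=\frac1T\,\Big\|\sum_{t=0}^{T-1}U^tv\Big\|^2 .
\]
We have $b(l)=2k|\sin(\xi/2)|$. So \eqref{eq-sum}, Theorem~\ref{thm-dec}(i) and \eqref{eq-J0} give
\[
0\le\chi_T(\xi)\le\min\big\{T,\;C+C(k\xi)^{-2}\big\}.
\]
By continuity this holds for all $|\xi|\le\pi$. Integrating, we see that every Fourier coefficient of $\chi_T$ is at most $C(1+k^{-1}\sqrt T)$. The $m$-th Fourier coefficient of $\chi_{2T}$ is at least $\frac12\sum_{t<T}P_t(m)$, and (iii) follows.
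\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-arith}]
(i) Let $M$ be a power of $2$. The points $m\hbar/2\pi$ with $M\le m<2M$, together with $0$, are at mutual distance at least $\gamma(2M)^{-\nu}$ in $\RR/\ZZ$. Since $b(m)\ge4k\operatorname{dist}(m\hbar/2\pi,\ZZ)$, it follows that $\sum_{M\le m<2M}b(m)^{-4}\le C(\gamma k)^{-4}M^{4\nu}$. Summing over $M$, we get
\[
\eta\le C(\gamma k)^{-4}\sum_MM^{4\nu-2/3}e^{-M/k}\le C\gamma^{-4}\,k^{4\nu-14/3} .
\]
The right hand side tends to zero as $k\to\infty$, because $\nu<7/6$.

(ii) Let $\hbar\in[h,2h]$, with $h$ so small that $k\ge1$. For $m\le\pi/(2h)$ we have $b(m)\ge2Km/\pi$. These terms contribute at most $CK^{-4}$ to $\eta$, which is less than $\eta_\ve/2$ if $K_0$ is large.

For $m>\pi/(2h)$, the $m$-th term of \eqref{eq-eta} is at most $c_m|\sin(\hbar m/2)|^{-4}$, where $c_m=m^{-2/3}e^{-mh/K}(h/K)^4$. As $\hbar$ runs through $[h,2h]$, the argument $\hbar m/2$ covers an interval of length at least $\pi/4$. So the average over $\hbar$ of $\min\{1,c_m|\sin(\hbar m/2)|^{-4}\}$ is at most $Cc_m^{1/4}$. Since $\sum_mc_m^{1/4}\le C(h/K)^{1/6}$, Markov's inequality shows that the proportion of $\hbar$ for which these terms add up to $\eta_\ve/2$ or more tends to zero with $h$.
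\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-as}]
It suffices to treat a fixed $\sigma$. By parts (i) and (iii) of Theorem~\ref{main}, the quantities
\[
\sum_{|m|\le T^{1/2-\sigma}}\overline P{}^\omega_T(m)\qquad\text{and}\qquad T^{-1-\sigma}\sum_mm^2\,\overline P{}^\omega_T(m)
\]
have averages over $\omega$ at most $CT^{-\sigma}$ and $2DT^{-\sigma}$, respectively. These bounds are summable over the powers of $2$, so for almost every $\omega$ both quantities tend to zero along this sequence. Since $\overline P{}^\omega_T\le2\overline P{}^\omega_{T'}$ for $T\le T'\le2T$, they tend to zero as $T\to\infty$ without restriction. In particular,
\[
\tfrac12\,T^{1-2\sigma}\le\sum_mm^2\,\overline P{}^\omega_T(m)\le T^{1+\sigma}
\]
for large $T$. Letting $\sigma\downarrow0$ along a sequence completes the proof.
\end{proof}

\end{document}
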